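# Ideal-related lifting without Property (UBS), and the primitive ideal spaces of separable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ideal-related Choi–Effros lifting theorem with no nuclearity, separability or Property (UBS) assumption on the ideal, and in a form that allows non-exact domains. Over second countable spaces we determine exactly which continuity condition the domain must satisfy. It follows that $KK(X;A,B)\cong \mathrm E(X;A,B)$ for continuous nuclear $A$ and every separable $B$. The main tool is a selection theorem with values in an arbitrary C\*-algebra. Combining it with a topological construction, we also show that every second countable, locally compact, sober space is the primitive ideal space of a separable nuclear C\*-algebra.

## 1. Introduction

### Terminology

Ideals are closed and two-sided, $\mathbb I(A)$ is the lattice of ideals of $A$, and $\langle S\rangle$ is the ideal generated by $S$. We write c.p. for completely positive and c.p.c. for completely positive and contractive. A c.p. map is *nuclear* if it is a point-norm limit of maps that factor through matrix algebras by c.p. maps.

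Let $X$ be a topological space with lattice of open sets $\mathbb O(X)$. An *$X$-C\*-algebra* is a C\*-algebra $A$ with an order-preserving map $\mathbb O(X)\to\mathbb I(A)$, $U\mapsto A(U)$. Following [G1], we call $A$:

- *upper semicontinuous* if this map preserves all suprema;
- *finitely upper semicontinuous* if $A(\emptyset)=0$ and $A(U\cup V)=A(U)+A(V)$;
- *lower semicontinuous* if it preserves all infima, or equivalently if for each $a\in A$ there is a smallest open set $U_a$ with $a\in A(U_a)$;
- *continuous* if it is upper and lower semicontinuous;
- a *C\*-algebra over $X$* if it preserves all suprema and finite infima.

Empty suprema and infima are included. A map $\phi\colon A\to D$ is *equivariant* if $\phi(A(U))\subseteq D(U)$ for all $U$. An *extension of $X$-C\*-algebras* is an exact sequence
$$0\to B\to E\xrightarrow{\ \pi\ }D\to0\tag{1.1}$$
with $B(U)=B\cap E(U)$ and $D(U)=\pi(E(U))$ for all $U$.

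An equivariant c.p. map $\phi\colon A\to D$ is *$X$-residually nuclear* if all the induced maps $A/A(U)\to D/D(U)$ are nuclear. We call a c.p. map *totally nuclear* if the induced map $A/I\to D/J$ is nuclear for all ideals with $\phi(I)\subseteq J$. This is automatic if $A$ or $D$ is nuclear. Moreover:

> **(N)** Every nuclear map out of an exact C\*-algebra is totally nuclear.

This is due to Dadarlat [D]. It also follows from [BO, Corollary 3.8.8] and the local reflexivity of exact C\*-algebras.

### Previous results

The strongest ideal-related version of the Choi–Effros [CE] and Effros–Haagerup [EH] theorems that I know of is Gabe's.

**Theorem** ([G1, Theorem 5.6]). *In (1.1), let $B$ be separable with Property (UBS). Let $A$ be separable, exact and lower semicontinuous. An equivariant c.p. map $\phi\colon A\to D$ has an equivariant c.p. lift if (i) $\phi$ is nuclear, or (ii) $E$ is exact and $B$ is nuclear.*

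Property (UBS) says that the action on $B$ is generated, through a c.p. map, by a separable commutative upper semicontinuous $X$-C\*-algebra. It implies upper semicontinuity. Gabe verifies it for separable upper semicontinuous $B$ in three cases: $X$ is finite, $B$ is a $C_0(X)$-algebra over a second countable locally compact Hausdorff space, or $B$ is nuclear. The last case uses a deep theorem of Kirchberg and Rørdam [KR, Theorem 6.11].

He deduces that $KK(X;A,B)\cong\mathrm E(X;A,B)$ when $A$ is continuous and *both* algebras are nuclear [G1, Theorem 6.2]. Nuclearity of $B$ was known to be unnecessary when $X$ is finite or locally compact Hausdorff ([G1, Remark 6.3], [DM, Theorem 5.4]). Gabe also records that Kirchberg announced results overlapping with [G1].

### New results

**Theorem A.** *Let $X$ be any space, and let (1.1) be an extension of $X$-C\*-algebras with $B$ finitely upper semicontinuous. Let $A$ be separable and lower semicontinuous, and let $\phi\colon A\to D$ be an equivariant c.p.c. map.*

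1. *If $\phi$ is totally nuclear, for instance if $A$ is exact and $\phi$ is nuclear, then $\phi$ has an $X$-residually nuclear c.p.c. lift.*
2. *If $E$ is exact and $B$ is nuclear and $\sigma$-unital, then $\phi$ has an equivariant c.p.c. lift.*

This contains Gabe's theorem. In part 1 nothing is assumed about the C\*-algebra underlying $B$, and neither part requires $A$ to be exact. The condition on the action on $B$ cannot be dropped (Remark 5.1).

The condition on $A$ can be made optimal. Call $A$ *weakly lower semicontinuous* if the following holds.

> Whenever $a\notin A(U)$, there are open sets $V_1,\dots,V_n$ ($n\ge0$), none contained in $U$, such that every open $W$ with $a\in A(W)$ contains some $V_i$.

Lower semicontinuity implies this, with $V_1=U_a$. If $X$ is finite, every action satisfies it.

**Theorem B.** *Let $A$ be a separable $X$-C\*-algebra. Consider the following statements.*

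1. *$A$ is weakly lower semicontinuous.*
2. *For every extension (1.1) with $E$ upper semicontinuous, every $X$-residually nuclear c.p.c. map $A\to D$ has an $X$-residually nuclear c.p.c. lift.*

*Then 1 implies 2. If $X$ is second countable, they are equivalent.*

**Theorem C.** *Let $X$ be second countable and let $A$ be a separable nuclear C\*-algebra over $X$. Then $A$ is continuous if and only if every extension $0\to B\to E\to A\to0$ of separable C\*-algebras over $X$ has an equivariant c.p.c. section. In that case the natural map*
$$KK(X;A,B)\to\mathrm E(X;A,B)$$
*is an isomorphism for every separable C\*-algebra $B$ over $X$. In particular, $KK(X;A,-)$ is half-exact on all extensions of separable C\*-algebras over $X$.*

These results rest on a selection theorem. Given a map $\Theta\colon\mathbb I(A)\to\mathbb I(E)$, call a c.p. map $\psi\colon A\to E$ *$\Theta$-nuclear* if, for every ideal $I$, we have $\psi(I)\subseteq\Theta(I)$ and the induced map $A/I\to E/\Theta(I)$ is nuclear.

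**Theorem D.** *Let $A$ be separable, let $E$ be any C\*-algebra, and let $\Theta\colon\mathbb I(A)\to\mathbb I(E)$ preserve suprema. For every $a\in A_+$, $\varepsilon>0$ and positive $e\in\Theta(\langle(a-\varepsilon)_+\rangle)$, there is a $\Theta$-nuclear map $\psi$ with*
$$\|\psi\|\le\|e\|,\qquad\psi(a)\ge\varepsilon e.$$
*If $E$ is separable, there is a $\Theta$-nuclear map $\psi$ with $\langle\psi(I)\rangle=\Theta(I)$ for all $I$.*

Earlier realisation results assume that $E$ is nuclear [G2, Proposition 5.5], or that it has a suitable commutative model, such as a regular abelian subalgebra of $E\otimes\mathcal O_2$ [HK, Section 2].

Finally, we determine the spaces that occur in the ideal-related classification of nuclear C\*-algebras. Compact sets need not be Hausdorff. A space is *locally compact* if every point has a base of compact neighbourhoods. It is *sober* if every irreducible closed set is the closure of a unique point.

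**Theorem E.** *For a topological space $X$, the following are equivalent.*

1. *$X$ is second countable, locally compact and sober.*
2. *$X\cong\operatorname{Prim}A$ for a separable C\*-algebra $A$.*
3. *$X\cong\operatorname{Prim}A$ for a separable nuclear C\*-algebra $A$.*

The implication 2⇒1 is classical. Harnisch and Kirchberg [HK, Section 1] record 1⇒2 as an unsolved problem. They characterise the sober spaces satisfying 3 by the existence of a suitable map from a locally compact Polish space, and we show that such a map always exists. Spaces with a base of compact open sets were realised by Bratteli and Elliott [BE]. The case of coherent spaces was announced by Ioffe and Kirchberg [K].

## 2. The selection theorem

Earlier proofs apply Michael's selection theorem to a commutative model of $E$. We instead subdivide a positive element of $E$ along finer and finer covers of the pure state space of $A$. The construction resembles that of Milutin's averaging operators, and the pieces need not commute.

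A norm-convergent series $e=\sum e_i$ of positive elements may be rearranged and regrouped freely. For bounded scalars $\lambda_i$, the series $\sum\lambda_ie_i$ converges, and
$$\Big\|\sum\lambda_ie_i\Big\|\le\|e\|\sup_i|\lambda_i|.\tag{2.1}$$
For finite sums this holds because a positive map on $\mathbb C^n$ attains its norm at the unit. The general case follows by applying the finite case to tails.

**Lemma 2.1.** *Let $J_1,J_2,\dots$ be ideals with supremum $J$. Every $e\in J_+$ is a norm-convergent sum $\sum_ie_i$ with $e_i\in(J_i)_+$.*

*Proof.* The algebraic sum of the $J_i$ contains an approximate unit of positive contractions for $J$. Put $r_0=e$. Choose members $u_k$ of this approximate unit so that the positive elements
$$r_k=r_{k-1}-r_{k-1}^{1/2}u_kr_{k-1}^{1/2}$$
have norm at most $2^{-k}$. Then $e=\sum_k(r_{k-1}-r_k)$. Each term lies in some $(J_1+\dots+J_n)_+=(J_1)_++\dots+(J_n)_+$. Split the terms accordingly and regroup. ∎

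*Proof of Theorem D.* We may assume $e\ne0$. Fix a metric for the weak\* topology on the unit ball of $A^*$. This ball is compact, so for each $b\in A$ the numbers
$$m_n(b)=\sup\{|\rho(b)-\rho'(b)|:\operatorname{dist}(\rho,\rho')\le2^{-n}\}$$
tend to zero.

Let $P(A)$ be the pure state space. The map $\kappa\colon P(A)\to\operatorname{Prim}A$, which sends a state to the kernel of its GNS representation, is open [Pe, Theorem 4.3.3]. For open $O\subseteq P(A)$, let $I_O$ be the ideal with
$$\kappa(O)=\{\mathfrak p\in\operatorname{Prim}A:I_O\not\subseteq\mathfrak p\}.$$
The map $O\mapsto\Theta(I_O)$ takes unions to suprema. Moreover,
$$I_O\not\subseteq I\ \Longrightarrow\ \text{some }\rho\in O\text{ vanishes on }I,\tag{2.2}$$
because some primitive ideal contains $I$ but not $I_O$.

Put $O_\emptyset=\{\rho\in P(A):\rho(a)>\varepsilon\}$ and $e_\emptyset=e$. If a primitive ideal $\mathfrak p$ does not contain $(a-\varepsilon)_+$, then an irreducible representation with kernel $\mathfrak p$ has a vector state in $O_\emptyset$. Thus $(a-\varepsilon)_+\in I_{O_\emptyset}$ and $e\in\Theta(I_{O_\emptyset})$. In particular $O_\emptyset$ is nonempty.

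Since $P(A)$ is a separable metric space, Lemma 2.1 lets us choose recursively, for all finite words $w$ in $\mathbb N$, nonempty open sets $O_w$ and positive elements $e_w\in\Theta(I_{O_w})$ such that
$$O_w=\bigcup_{i\in\mathbb N}O_{wi},\qquad\operatorname{diam}O_{wi}\le2^{-|w|-1},\qquad e_w=\sum_{i\in\mathbb N}e_{wi}.$$
Repetitions among the sets $O_{wi}$ are allowed. Choose $\rho_w\in O_w$ and define
$$\psi_n(b)=\sum_{|w|=n}\rho_w(b)e_w.$$
Each $\psi_n$ is c.p., with $\|\psi_n\|\le\|e\|$ and $\psi_n(a)\ge\varepsilon e$.

For $k>n\ge1$, write $v|n$ for the initial segment of length $n$ of a word $v$. By (2.1),
$$\|\psi_k(b)-\psi_n(b)\|=\Big\|\sum_{|v|=k}\big(\rho_v(b)-\rho_{v|n}(b)\big)e_v\Big\|\le m_n(b)\|e\|.$$
So $\psi_n$ converges point-norm to a c.p. map $\psi$ with $\|\psi\|\le\|e\|$ and $\psi(a)\ge\varepsilon e$.

Fix an ideal $I$, and let $Q\colon E\to E/\Theta(I)$ be the quotient map. If $Q(e_w)\ne0$, then $I_{O_w}\not\subseteq I$, so (2.2) gives $\rho'_w\in O_w$ vanishing on $I$. Put
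$$\psi_n'(b)=\sum_{|w|=n,\ Q(e_w)\neq0}\rho_w'(b)\,Q(e_w).$$
This map vanishes on $I$. The induced map on $A/I$ is nuclear, since its partial sums factor through finite-dimensional commutative algebras. By (2.1), $\|\psi_n'(b)-Q\psi_n(b)\|\le m_n(b)\|e\|$, so $\psi_n'\to Q\psi$ point-norm. Hence $\psi$ is $\Theta$-nuclear.

Now let $E$ be separable. Enumerate as $(b_j)$ the elements $(c-1/l)_+$, where $l\in\mathbb N$ and $c$ runs through a countable dense subset of $A_+$. Every ideal is generated by the $b_j$ that it contains. Choose strictly positive contractions $e_{jk}\in\Theta(\langle(b_j-1/k)_+\rangle)$, and $\Theta$-nuclear contractions $\psi_{jk}$ with $\psi_{jk}(b_j)\ge e_{jk}/k$.

The map $\psi=\sum_{j,k}2^{-j-k}\psi_{jk}$ is $\Theta$-nuclear, and $\langle\psi(I)\rangle$ contains $e_{jk}$ whenever $b_j\in I$. Since $\Theta$ preserves suprema, these elements generate $\Theta(I)$. ∎

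## 3. Separation through factor representations

A convex cone $\mathscr C$ of c.p. maps $A\to D$ is *operator convex* if, for every $\psi\in\mathscr C$, it contains all maps
$$d^*\psi(\cdot)d\qquad\text{and}\qquad\sum_{j,l=1}^kd_j^*\psi(x_j^*\,\cdot\,x_l)d_l\qquad(x_j\in A,\ d,d_j\in D).$$
"Closed" refers to the point-norm topology. The nuclear maps form a closed operator convex cone [G1, Example 2.2], and hence so do the $\Theta$-nuclear maps.

For a representation $\sigma$ of $D$, put
$$I_\sigma=\{a\in A:\sigma\psi(a)=0\text{ for all }\psi\in\mathscr C\}.$$
This is an ideal, because by polarisation each map $d^*\psi(x^*\cdot y)d'$ is a linear combination of members of $\mathscr C$.

The next result adapts the Hahn–Banach argument of [KR, Proposition 4.2] and [G1, Theorem 2.5]. Passing to factor representations makes exactness unnecessary. The idea of testing cones in factor representations goes back to Kirchberg's work on residually nuclear maps.

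**Proposition 3.1.** *Let $\mathscr C$ be a closed operator convex cone of maps $A\to D$, and let $\phi\colon A\to D$ be c.p. Suppose that, for every factor representation $\sigma$ of $D$, the map $\sigma\phi$ vanishes on $I_\sigma$ and induces a nuclear map $A/I_\sigma\to\sigma(D)$. Then $\phi\in\mathscr C$.*

*Proof.* Suppose $\phi\notin\mathscr C$. Then there are $a_1,\dots,a_n\in A$ such that $(\phi(a_i))_i$ lies outside the closure of the cone $\{(\psi(a_i))_i:\psi\in\mathscr C\}\subseteq D^n$.

*Step 1: a factor representation.* For $f=(f_i)\in(D^*)^n$, write $\|f\|=\sum\|f_i\|$ and $f[\psi]=\operatorname{Re}\sum f_i(\psi(a_i))$. The set
$$S=\{f:\|f\|\le1,\ f[\psi]\le0\text{ for all }\psi\in\mathscr C\}$$
is convex and weak\* compact. By the Hahn–Banach and Krein–Milman theorems, it has an extreme point $f$ with $f[\phi]>0$. Necessarily $\|f\|=1$.

Let $z\in D^{**}$ be a central projection. By Kaplansky's density theorem, $z\psi(\cdot)$ is a point-weak\* limit of maps $d^*\psi(\cdot)d$ with $d\in D$. Hence $zf\in S$, and likewise $(1-z)f\in S$. Since $\|zf\|+\|(1-z)f\|=1$, extremality forces $zf=0$ or $(1-z)f=0$.

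Let $\omega$ be the sum of the positive functionals in the Jordan decompositions of the real and imaginary parts of the $f_i$. Then $\omega(z)=0$ or $\omega(1-z)=0$ for every central projection $z$. So the GNS representation $(\sigma,\mathcal H,\xi)$ of $\omega$ is a factor representation. Put $N=\sigma(D)'$. The Radon–Nikodym theorem gives $c_i\in N$ with $f_i(d)=\langle\sigma(d)c_i\xi,\xi\rangle$.

*Step 2: a representation of $A\otimes_{\max}N$.* Each c.p. map $\psi\colon A\to D$ defines a c.p. map and a positive functional on $A\otimes_{\max}N$ by
$$T_\psi(a\otimes c)=\sigma\psi(a)\,c,\qquad\eta_\psi(s)=\langle T_\psi(s)\xi,\xi\rangle.$$
Let $\mathscr K$ be the weak\* closure of $\{\eta_\psi:\psi\in\mathscr C\}$. For $\psi\in\mathscr C$ and $x=\sum_j x_j\otimes y_j$,
$$\eta_\psi(x^*sx)=\sum_{j,l}\big\langle T_\psi\big((x_j^*\otimes1)s(x_l\otimes1)\big)y_l\xi,\ y_j\xi\big\rangle.$$
Approximate each $y_j\xi$ by a vector $\sigma(d_j)\xi$. This approximates $\eta_\psi(x^*\cdot x)$ by $\eta_{\psi'}$, where $\psi'=\sum_{j,l} d_j^*\psi(x_j^*\cdot x_l)d_l\in\mathscr C$. Thus $\mathscr K$ is invariant under $\eta\mapsto\eta(x^*\cdot x)$.

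Let $\varrho$ be the direct sum of the GNS representations of the members of $\mathscr K$, and put $t=-\operatorname{Re}\sum a_i\otimes c_i$. For $\psi\in\mathscr C$ we have $\eta_\psi(t)=-f[\psi]\ge0$. The invariance of $\mathscr K$ therefore gives $\varrho(t)\ge0$.

*Step 3: the kernel of $\varrho$ on the algebraic tensor product $A\odot N$ is $I_\sigma\odot N$.* All members of $\mathscr K$ vanish on the ideal $I_\sigma\odot N$, so $\varrho$ does too.

Conversely, suppose $\varrho(s)=0$, where $s=\sum x_j\otimes y_j$ and the $y_j$ are linearly independent. For $\psi\in\mathscr C$ and $d\in D$,
$$\langle T_\psi(s)\sigma(d)\xi,\sigma(d)\xi\rangle=\eta_{d^*\psi(\cdot)d}(s)=0.$$
Hence $\sum_j\sigma\psi(x_j)y_j=0$. By the theorem of Murray and von Neumann, multiplication is injective on the algebraic tensor product of a factor with its commutant. So $\sigma\psi(x_j)=0$ for all $j$ and $\psi$, that is, $x_j\in I_\sigma$.

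*Step 4: the contradiction.* By Step 3, $\|\varrho(\cdot)\|$ is a C\*-norm on $(A/I_\sigma)\odot N$. By Takesaki's theorem it dominates the spatial norm. So the image of $t$ in $(A/I_\sigma)\otimes_{\min}N$ is positive.

The nuclearity hypothesis implies that $\eta_\phi$ factors through a positive functional on this spatial tensor product [BO, Lemma 3.6.10]. Thus $-f[\phi]=\eta_\phi(t)\ge0$, a contradiction. ∎

## 4. The lifting theorems

The next lemma is Arveson's argument [A], in the form of [G1, Lemma 2.6]. We include the proof to record the norm of the lift.

**Lemma 4.1.** *Let $A$ be separable, let $\pi\colon E\to D$ be a surjective \*-homomorphism, and let $\mathscr C$ be a closed operator convex cone of maps $A\to E$. Every c.p.c. map $\phi$ in the point-norm closure of $\pi\circ\mathscr C$ has a contractive lift in $\mathscr C$.*

*Proof.* Using approximate units, one sees that $\mathscr C$ is also stable under compression by elements of the unitisation of $E$.

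Let $F\subseteq A$ be finite and let $\varepsilon>0$. Choose a positive contraction $u\in A$ with $\|uau-a\|<\varepsilon$ for $a\in F$. Choose $\psi\in\mathscr C$ with $\|\pi\psi(b)-\phi(b)\|<\varepsilon$ for $b\in uFu\cup\{u^2\}$. There is a positive contraction $h\in\ker\pi$ with $\|(1-h)\psi(u^2)(1-h)\|<1+\varepsilon$. Then
$$(1+\varepsilon)^{-1}(1-h)\psi(u\cdot u)(1-h)$$
is a contraction in $\mathscr C$. Hence there are contractions $\psi_n\in\mathscr C$ with $\pi\psi_n\to\phi$ point-norm.

Let $(a_j)$ be dense in $A$. Passing to a subsequence, assume that $\|\pi\psi_{n+1}(a_j)-\pi\psi_n(a_j)\|<2^{-n}$ for $j\le n$. Inductively replace $\psi_{n+1}$ by
$$h^{1/2}\psi_n(\cdot)h^{1/2}+(1-h)^{1/2}\psi_{n+1}(\cdot)(1-h)^{1/2},$$
where $h$ belongs to a quasicentral approximate unit of $\ker\pi$. The new map is a contraction in $\mathscr C$ with the same composition with $\pi$. For $h$ far enough along, it differs from $\psi_n$ by less than $2^{-n}$ on $a_1,\dots,a_n$. The modified sequence converges to the required lift. ∎

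Let $\operatorname{Spec}E$ be the set of proper prime ideals of $E$. Its open sets are the sets $\{q:J\not\subseteq q\}$, and they correspond bijectively to the ideals $J$ of $E$.

Call a family $(I_q)_{q\in\operatorname{Spec}E}$ of ideals of $A$ *admissible* if $\{q:I\not\subseteq I_q\}$ is open for every ideal $I$ of $A$. Such a family defines a map $\Theta\colon\mathbb I(A)\to\mathbb I(E)$ by
$$\Theta(I)\subseteq q\iff I\subseteq I_q.\tag{4.1}$$
It is immediate from (4.1) that $\Theta$ preserves suprema.

**Proposition 4.2.** *Let $A$ be separable, let $(I_q)$ be admissible, and let $\pi\colon E\to D$ be a surjective \*-homomorphism. Let $\phi\colon A\to D$ be c.p.c. Suppose that, for every prime $q\supseteq\ker\pi$, we have $\phi(I_q)\subseteq\pi(q)$ and the induced map $A/I_q\to D/\pi(q)$ is nuclear. Then $\phi$ has a $\Theta$-nuclear c.p.c. lift.*

*Proof.* Let $\mathscr C$ be the cone of $\Theta$-nuclear maps. The closure $\mathscr C'$ of $\pi\circ\mathscr C$ is a closed operator convex cone. Let $\sigma$ be a factor representation of $D$, and form $I_\sigma$ with respect to $\mathscr C'$. The ideal $q=\ker(\sigma\pi)$ is prime.

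We claim that $I_\sigma\subseteq I_q$. Let $a\in A_+\setminus I_q$, and choose $\varepsilon>0$ with $(a-\varepsilon)_+\notin I_q$. By (4.1), there is a positive $e\in\Theta(\langle(a-\varepsilon)_+\rangle)\setminus q$. Theorem D gives $\psi\in\mathscr C$ with $\psi(a)\ge\varepsilon e$. Thus $\sigma\pi\psi(a)\ne0$, so $a\notin I_\sigma$.

Consequently $\sigma\phi$ induces the nuclear map $A/I_\sigma\to A/I_q\to D/\pi(q)\cong\sigma(D)$. Proposition 3.1 gives $\phi\in\mathscr C'$, and Lemma 4.1 gives the lift. ∎

The families used below satisfy
$$E(U)\subseteq q\ \Longrightarrow\ A(U)\subseteq I_q.\tag{4.2}$$
By (4.1), this says that $\Theta(A(U))\subseteq E(U)$. So every $\Theta$-nuclear map is then $X$-residually nuclear.

*Proof of Theorem A, part 1.* Define $I_q$ in two cases.

- If $q\supseteq B$, let $I_q$ be the largest ideal of $A$ with $\phi(I_q)\subseteq\pi(q)$.
- If $q\not\supseteq B$, let $I_q$ be the closure of $\bigcup\{A(U):E(U)\subseteq q\}$.

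In the second case, primeness shows that $E(U)\subseteq q$ if and only if $B(U)\subseteq q$. The union is therefore nonempty and directed, since $B$ is finitely upper semicontinuous. Condition (4.2) holds by equivariance of $\phi$ in the first case, and by definition in the second.

We check admissibility. Suppose $I\not\subseteq I_q$. Choose $a\in I_+$ and $\varepsilon>0$ with $b=(a-\varepsilon)_+\notin I_q$, and put
$$J=E(U_b)\cap\pi^{-1}(\langle\phi(I)\rangle).$$
The first of these two ideals is not contained in $q$, by (4.2). The second contains $B$, and if $q\supseteq B$ it is not contained in $q$ by the definition of $I_q$. So neither is contained in $q$, and primeness gives $J\not\subseteq q$.

Let $r$ be a prime ideal with $I\subseteq I_r$. If $r\supseteq B$, then $\pi^{-1}(\langle\phi(I)\rangle)\subseteq r$. Otherwise, there is an open $W$ with $E(W)\subseteq r$ and $\operatorname{dist}(a,A(W))<\varepsilon$. Then $b\in A(W)$, so $U_b\subseteq W$ and $E(U_b)\subseteq r$. In both cases $J\subseteq r$.

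Thus $\{r:J\not\subseteq r\}$ is a neighbourhood of $q$ on which $I\not\subseteq I_r$, which proves admissibility. Since $\phi$ is totally nuclear, Proposition 4.2 applies. ∎

*Proof of Theorem A, part 2.* We use the Busby map, as in [G1]. Give the multiplier algebra the action $M(B)(U)=\{m:mB\subseteq B(U)\}$, and give $M(B)/B$ the quotient action. Then $0\to B\to M(B)\to M(B)/B\to0$ is an extension of $X$-C\*-algebras. The Busby map $\tau\colon D\to M(B)/B$ is equivariant, since $E(U)B\subseteq B(U)$.

The quotient $D$ of $E$ is exact. By [G1, Corollary 3.3], the Busby map of an extension with exact middle algebra and $\sigma$-unital nuclear ideal is nuclear. So $\tau$ is totally nuclear by (N). If $\tau\phi(I)\subseteq J$, the map induced by $\tau\phi$ factors through the nuclear map induced by $\tau$ on $D/\tau^{-1}(J)$. Thus $\tau\phi$ is totally nuclear, and part 1 gives an equivariant c.p.c. lift $\psi_0\colon A\to M(B)$.

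Identify $E$ with the pullback of $M(B)$ and $D$ over $M(B)/B$. Then $\psi=(\psi_0,\phi)$ is a c.p.c. lift of $\phi$. For $a\in A(U)$, choose $y\in E(U)$ with $\pi(y)=\phi(a)$. Then $\psi(a)-y\in B\cap M(B)(U)=B(U)$, so $\psi(a)\in E(U)$. ∎

*Proof of Theorem B, 1⇒2.* Since $E$ is upper semicontinuous, for each prime $q$ there is a largest open set $U^q$ with $E(U^q)\subseteq q$. Put $I_q=A(U^q)$. Then (4.2) holds.

Let $a\in I\setminus I_q$, and choose $V_1,\dots,V_n$ for the pair $(a,U^q)$ by weak lower semicontinuity. The set
$$\{r:E(V_i)\not\subseteq r\text{ for all }i\}=\{r:V_i\not\subseteq U^r\text{ for all }i\}$$
is an open neighbourhood of $q$ on which $a\notin I_r$. So the family is admissible.

For $q\supseteq B$, the map $A/I_q\to D/\pi(q)$ factors through the nuclear map $A/A(U^q)\to D/D(U^q)$. Now apply Proposition 4.2. ∎

## 5. Converses and E-theory

*Proof of Theorem B, 2⇒1.* Let $X$ be second countable, and suppose that weak lower semicontinuity fails for some $a\notin A(U)$. Then $U\ne X$, since for $U=X$ the empty family works.

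List, with repetitions if necessary, the members $V_1,V_2,\dots$ of a countable base that are not contained in $U$. For each $n$ there is an open set $W_n$ with $a\in A(W_n)$ that contains none of $V_1,\dots,V_n$. Put $W_\infty=U$ and
$$E=C(\mathbb N\cup\{\infty\}),\qquad E(V)=C_0(\{n\le\infty:V\not\subseteq W_n\}).$$
The set on the right is open: if $V\not\subseteq U$, then $V$ contains some $V_i$, and so $V\not\subseteq W_n$ for $n\ge i$. This action preserves suprema.

Let $\pi\colon E\to D=\mathbb C$ be evaluation at $\infty$, and give its kernel and image the induced actions. Choose a state $\phi$ of $A$ that vanishes on $A(U)$ and has $\phi(a)\ne0$. It is $X$-residually nuclear. An equivariant lift $\psi$ would satisfy $\psi(a)\in E(W_n)$, and hence $\psi(a)(n)=0$, for every finite $n$. Continuity would give $\phi(a)=0$. So no such lift exists. ∎

*Proof of Theorem C.* Suppose $A$ is continuous. Theorem A, applied to $\mathrm{id}_A$, gives the sections.

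The algebra $C_0(\mathbb R,A)\otimes\mathbb K$ is also separable, nuclear and continuous [G1, Lemma 4.9]. So every extension of separable C\*-algebras over $X$ with this quotient has an equivariant c.p.c. section. By [DM, Corollary 5.3], this property implies that $KK(X;A,B)\to\mathrm E(X;A,B)$ is an isomorphism for every separable $B$ over $X$. Half-exactness follows from that of $\mathrm E(X;A,-)$, proved in [DM].

Suppose now that $A$ is not continuous. Then there are open sets $U_\alpha$ and an element $a\in\bigcap_\alpha A(U_\alpha)\setminus A(U)$, where $U$ is the interior of $\bigcap_\alpha U_\alpha$. Choose a primitive ideal $q\supseteq A(U)$ with $a\notin q$.

The family $\mathcal F=\{V:A(V)\not\subseteq q\}$ is a filter of open sets that does not contain $U$. Each member of $\mathcal F$ contains a basic open set belonging to $\mathcal F$. So there is a decreasing sequence $(V_n)$ in $\mathcal F$ such that each member of $\mathcal F$ contains some $V_n$. Since $V_n$ is open and not contained in $U$, we can choose $\alpha_n$ and $x_n\in V_n\setminus U_{\alpha_n}$. Put
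$$E=\{(b,t)\in A\oplus\ell^\infty(\mathbb N,A/q):t_n\to b+q\},$$
$$E(V)=\{(b,t)\in E:b\in A(V),\ t_n=0\text{ whenever }x_n\notin V\}.$$

The projection $\pi\colon E\to A$ maps $E(V)$ onto $A(V)$. Indeed, if $V\in\mathcal F$ then $x_n\in V$ for large $n$, and otherwise $A(V)\subseteq q$. The kernel $B=c_0(\mathbb N,A/q)$, with the induced action, is a C\*-algebra over $X$.

An ideal $J$ of $E$ is determined by $J\cap B$ and $\pi(J)$, and both operations preserve suprema and finite infima. So $E$ is a separable C\*-algebra over $X$.

An equivariant section would send $a$ to an element $(a,t)\in\bigcap_nE(U_{\alpha_n})$. Then $t=0$, so $a\in q$, a contradiction. ∎

**Remark 5.1.** Theorem A fails with no condition on the action on $B$. Let $X=[0,1]$, $A=D=C(X)$ and $E=C(X\times[0,1])$. Let $\pi$ be restriction to $t=0$, and put
$$E(U)=C_0(\{(x,t):[x-t,x+t]\cap X\subseteq U\}).$$
Then $D(U)=C_0(U)$. For $t>0$, choose distinct $x_1,x_2\in[x-t,x+t]\cap X$. If $\psi\colon A\to E$ is linear and equivariant, then $\psi(\cdot)(x,t)$ vanishes on $A(X\setminus\{x_1\})+A(X\setminus\{x_2\})=A$. Hence $\psi=0$, and $\mathrm{id}_A$ has no equivariant c.p. lift.

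## 6. Primitive ideal spaces

It remains to prove 1⇒3 in Theorem E. Adjoin to $X$ a point whose only neighbourhood is the whole space. The resulting space is compact, still satisfies 1, and contains $X$ as an open subset. Since nuclearity passes to ideals, **we may assume that $X$ is compact and nonempty**.

**Proposition 6.1.** *There are a compact metric space $Y$ and a continuous map $p\colon Y\to X$ such that $p^{-1}\colon\mathbb O(X)\to\mathbb O(Y)$ is injective and preserves all infima.*

We obtain $Y$ as a limit of finite graphs, in the spirit of Anderson's dimension-raising open maps on the Menger curve.

For open sets, write $U\Subset V$ if $U\subseteq K\subseteq V$ for some compact $K$. A finite union of sets $\Subset V$ is again $\Subset V$. Local compactness gives
$$U\Subset\bigcup_{i=1}^kV_i\ \Longrightarrow\ U\Subset\bigcup_{i=1}^kV_i'\quad\text{for some open }V_i'\Subset V_i.\tag{6.1}$$
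To see this, cover the compact set by the interiors of finitely many compact neighbourhoods, each contained in some $V_i$. The case $k=1$ shows that $\Subset$ can be interpolated.

Work in the real Hilbert space $\ell^2$. A *configuration* consists of a number $\delta>0$ and a finite set $\mathcal S$ of pairs $(z,W)$, where $z\in\ell^2$ is finitely supported and $W\subseteq X$ is open and nonempty. We require that the sets $W$ cover $X$, and that
$$W\Subset\bigcup\{W':(z',W')\in\mathcal S,\ \|z-z'\|\le\delta\}\qquad\text{for all }(z,W)\in\mathcal S.\tag{6.2}$$
For $y\in\ell^2$, put
$$N(y)=\bigcup\{W:(z,W)\in\mathcal S,\ \|y-z\|\le4\delta\}.$$

**Lemma 6.2.** *Let $(\mathcal S,\delta)$ be a configuration, and let $U_0,U_1,U_2$ be open sets with $U_0\Subset U_1$. There is a configuration $(\mathcal S',\delta')$ with $\delta'=\delta/20$, and associated sets $N'(y)$, such that:*

- **(a)** *$N'(y)\Subset N(y)$ for all $y$.*
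- **(b)** *If $N(y)\subseteq U_1\cup U_2$, then $N'(y)\subseteq U_1$ or $N'(y)\subseteq U_2$.*
- **(c)** *If $(z,W)\in\mathcal S$ and $x\in W$, there is $(z',W')\in\mathcal S'$ with $x\in W'$ and $\|z-z'\|\le2\delta$.*
- **(d)** *If $x\in U_0$, there is $(z',W')\in\mathcal S'$ with $x\in W'$ such that $N'(y)\subseteq U_1$ whenever $\|y-z'\|\le4\delta'$.*

*Proof. Splitting.* Replace each $(z,W)\in\mathcal S$ by the pairs $(z,W\cap U_1)$ and $(z,W\cap U_2)$, and keep $(z,W)$ as well if $W\not\subseteq U_1\cup U_2$. List the resulting pairs as $(y_s,G_s)$, with $s$ in a finite index set. Let $W_s$ be the set from which $G_s$ arose. Write $s\sim t$ if $\|y_s-y_t\|\le\delta$, allowing $s=t$.

By (6.2), $W_s\Subset\bigcup_{t\sim s}G_t$. Also $U_0\Subset U_1=\bigcup\{G_t:G_t\subseteq U_1\}$. Applying (6.1) to these finitely many relations and taking unions, we find open sets $H_t\Subset G_t$ with
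$$W_s\subseteq\bigcup_{t\sim s}H_t\quad\text{for all }s,\qquad U_0\subseteq\bigcup\{H_t:G_t\subseteq U_1\}.\tag{6.3}$$
In particular, $H_s\Subset G_s=\bigcup_{t\sim s}(G_s\cap H_t)$. By (6.1) and interpolation, for $s\sim t$ there are open sets
$$L_{st}^0\Subset L_{st}^1\Subset\dots\Subset L_{st}^{60}\Subset G_s\cap H_t,\qquad\text{with }H_s\Subset\bigcup_{t\sim s}L_{st}^0.\tag{6.4}$$

*The new configuration.* Choose distinct standard basis vectors $f_s$ outside the supports of all the $y_t$, and put $z_s=y_s+\delta f_s$. Let $\mathcal S'$ consist of the pairs
$$(z_s,H_s)\qquad\text{and}\qquad\Big(\big(1-\tfrac k{60}\big)z_s+\tfrac k{60}z_t,\ L_{st}^k\Big)\quad(s\sim t,\ 0\le k\le60),$$
omitting those whose open set is empty.

The sets $H_s$ cover $X$ by (6.3). For $s\sim t$ we have $\|z_s-z_t\|\le3\delta$, so consecutive points on a segment are at distance at most $\delta'$. The set $L_{st}^0$ sits at $z_s$, and $L_{st}^{60}$ sits at $z_t$. So (6.4) gives (6.2) for $(\mathcal S',\delta')$.

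*Verification.* Suppose that $(z,W')\in\mathcal S'$ and $\langle z,f_s\rangle>0$. This pair is $(z_s,H_s)$, or it comes from a segment indexed by $(s,t)$ or $(t,s)$. In every case
$$W'\Subset G_s\qquad\text{and}\qquad\|z-y_s\|\le2\delta.\tag{6.5}$$

For (a) and (b) we may assume $N'(y)\ne\emptyset$. Choose $(z,W')\in\mathcal S'$ with $\|y-z\|\le4\delta'$. Some $s$ satisfies $\langle z,f_s\rangle\ge\delta/2$. Every pair contributing to $N'(y)$ lies within $8\delta'<\delta/2$ of $z$, and so has positive $f_s$-coordinate. Also $\|y-y_s\|\le4\delta'+2\delta\le4\delta$. By (6.5),
$$N'(y)\Subset G_s\subseteq W_s\subseteq N(y).\tag{6.6}$$
This proves (a). If $N(y)\subseteq U_1\cup U_2$, then $W_s\subseteq U_1\cup U_2$, so $G_s$ is $W_s\cap U_1$ or $W_s\cap U_2$. This proves (b).

Part (c) follows from (6.3), since $\|z_t-y_s\|\le2\delta$ for $t\sim s$. For (d), choose $t$ with $x\in H_t$ and $G_t\subseteq U_1$, and take the pair $(z_t,H_t)$. If $\|y-z_t\|\le4\delta'$, then (6.6) holds with $s=t$. ∎

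*Proof of Proposition 6.1.* Fix a countable base $\mathcal B$ that contains $\emptyset$ and is closed under finite unions. Since $X$ is compact, $\mathcal S_0=\{(0,X)\}$ with $\delta_0=1$ is a configuration. Apply Lemma 6.2 repeatedly, using each triple $(U_0,U_1,U_2)$ in $\mathcal B$ with $U_0\Subset U_1$ infinitely often. This gives configurations $(\mathcal S_n,\delta_n)$ with $\delta_n=20^{-n}$, and associated sets $N_n(y)$. Put
$$Y=\{y\in\ell^2:N_n(y)\ne\emptyset\text{ for all }n\}.$$
The $n$-th condition defines a finite union of closed balls of radius $4\delta_n$. So $Y$ is closed and totally bounded, hence compact.

*The map $p$.* For $y\in Y$, let $\mathcal F_y$ consist of the open sets that contain some $N_n(y)$. By (a), this is a proper filter.

Suppose $N_n(y)\subseteq\bigcup_\alpha V_\alpha$ with the $V_\alpha$ open. By (a), $N_{n+1}(y)$ lies in a finite union of members of $\mathcal B$, each contained in some $V_\alpha$. By repeated use of (b) at later stages, one of these members belongs to $\mathcal F_y$. So some $V_\alpha$ belongs to $\mathcal F_y$.

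Thus $\mathcal F_y$ is a completely prime filter. Since $X$ is sober, it is the filter of open neighbourhoods of a unique point $p(y)$. For fixed $n$ and all $y'$ close enough to $y$, we have $N_n(y')\subseteq N_n(y)$, because only finitely many closed balls are involved. Hence $p$ is continuous.

*A covering property.* We claim:

> **(†)** If $(z,W)\in\mathcal S_n$ and $x\in W$, there is $y\in Y$ with $\|y-z\|\le4\delta_n$ such that every neighbourhood of $p(y)$ contains $x$.

Starting from $(z,W)$, part (c) gives pairs $(z_k,W_k)\in\mathcal S_k$ for $k\ge n$ with $x\in W_k$ and $\|z_{k+1}-z_k\|\le2\delta_k$. The limit $y$ of the $z_k$ satisfies $\|y-z_k\|\le4\delta_k$. So $x\in N_k(y)$ for all $k\ge n$, and by (a) for all $k$. This proves (†).

*Injectivity.* Suppose that $p^{-1}(U)\subseteq p^{-1}(V)$ and $x\in U$. Choose $U_0\Subset U_1\subseteq U$ in $\mathcal B$ with $x\in U_0$. By (d) and (†), there is $y\in Y$ with $p(y)\in U_1$ such that every neighbourhood of $p(y)$ contains $x$. Then $p(y)\in V$, so $x\in V$.

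*Infima.* Let $y$ lie in the interior $O$ of $\bigcap_\alpha p^{-1}(U_\alpha)$. Choose $n$ so that $O$ contains all points of $Y$ at distance at most $8\delta_n$ from $y$. If $x\in N_n(y)$, then (†) gives $y'\in O$ such that every neighbourhood of $p(y')$ contains $x$. Hence $x\in\bigcap_\alpha U_\alpha$.

So $N_n(y)$ is an open neighbourhood of $p(y)$ contained in $\bigcap_\alpha U_\alpha$. This shows $O\subseteq p^{-1}(\operatorname{int}\bigcap_\alpha U_\alpha)$. The reverse inclusion follows from continuity. ∎

Theorem E now follows from Proposition 6.1 and [HK, Theorem 1.4]. For completeness we give a short version of the Harnisch–Kirchberg construction, based on Theorem D.

*Proof of Theorem E.* Put $C=C(Y)$ and $\mathcal L=\{C_0(p^{-1}(U)):U\in\mathbb O(X)\}$. By Proposition 6.1, $\mathcal L\cong\mathbb O(X)$, and $\mathcal L$ is closed under all suprema and infima in $\mathbb I(C)$.

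Let $\Theta(I)$ be the smallest member of $\mathcal L$ containing $I$. Then $\Theta$ preserves suprema. Theorem D gives a c.p. map $\psi\colon C\to C$ with $\langle\psi(I)\rangle=\Theta(I)$. Thus $\psi(I)\subseteq I$ if and only if $I\in\mathcal L$.

Consider the C\*-correspondence $H=(C\otimes_\psi C)\oplus\ell^2(C)$ over $C$. An ideal $I$ satisfies $\langle H,IH\rangle\subseteq I$ exactly when $\psi(I)\subseteq I$, that is, when $I\in\mathcal L$.

Let $\mathcal T$ be the Toeplitz–Pimsner algebra, generated by $C$ and the creation operators $T_\xi$ on the Fock module $F=\bigoplus_{k\ge0}H^{\otimes k}$. It is separable, and it is nuclear because $C$ is [BO, Theorem 4.6.25].

For $I\in\mathcal L$, the quotient $H/HI$ is a correspondence over $C/I$ with Fock module $F/FI$. Let $K_I$ be the kernel of the action of $\mathcal T$ on $F/FI$. Then $K_I\cap C=I$, and $\mathcal T/K_I$ is the Toeplitz–Pimsner algebra of $H/HI$. That algebra is universal for Toeplitz representations of $H/HI$ [Pi, Theorem 3.4]. Since $\mathcal T/\langle I\rangle$ is generated by such a representation, the quotient map $\mathcal T/\langle I\rangle\to\mathcal T/K_I$ has an inverse. So $K_I=\langle I\rangle$.

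Let $\Phi(x)=\langle1,x1\rangle$ be the vacuum expectation $\mathcal T\to C$. Let $(\zeta_n)$ be the standard basis of $\ell^2(C)$, and put $s_n=T_{\zeta_n}$. Then $s_n^*cs_n=c$ for $c\in C$, and $s_n^*T_\xi=\langle\zeta_n,\xi\rangle\to0$ for $\xi\in H$. The algebra $\mathcal T$ is the closed span of $C$ and the nonempty words $T_{\xi_1}\cdots T_{\xi_k}T_{\eta_l}^*\cdots T_{\eta_1}^*$. Therefore
$$s_n^*xs_n\to\Phi(x)\qquad\text{for all }x\in\mathcal T.\tag{6.7}$$

Let $K$ be any ideal of $\mathcal T$, and put $I=K\cap C$. Then $I\in\mathcal L$, because $\langle\xi,c\eta\rangle=T_\xi^*cT_\eta$ for $\xi,\eta\in H$. By (6.7), $\Phi(K)\subseteq I$. So for $x\in K$ and homogeneous $\xi,\eta\in F$,
$$\langle\xi,x\eta\rangle=\Phi(T_\xi^*xT_\eta)\in I.$$
Hence $K\subseteq K_I=\langle I\rangle\subseteq K$.

Thus $K\mapsto K\cap C$ is an order isomorphism $\mathbb I(\mathcal T)\cong\mathcal L\cong\mathbb O(X)$. Both $\operatorname{Prim}\mathcal T$ and $X$ are sober, so they are homeomorphic. ∎
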